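\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\NLS}{\mathsf{NLS}}
\newcommand{\sG}{\mathsf{sG}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Sharp Well-posedness of the NLS Hierarchy and the Nonrelativistic Limit of the Sine-Gordon Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

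\begin{document}
\maketitle

\begin{abstract}
We prove that every flow of the focusing and defocusing NLS hierarchies is globally well-posed in $H^s(\R)$ for all $s>-\frac12$, and that this range is optimal for each nonlinear flow. The proof shows that an approximation of Jost solutions and transmission coefficients at nonreal spectral parameters forces an approximation of the dynamics, for all flows at once. By approximating the sine-Gordon transmission coefficient in the nonrelativistic regime, we also obtain the NLS limit of the sine- and sinh-Gordon equations in $H^s(\R)$ for $-\frac12<s<0$, on arbitrary bounded time intervals.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $N\ge2$ and $\nu\in\{1,-1\}$. This paper concerns the flows
\begin{equation}\tag{$\NLS_n$}\label{NLSn}
 i\partial_{t_n}q=F_n(q),\qquad n=0,\dots,N,
\end{equation}
of the NLS hierarchy, which is defocusing for $\nu=1$ and focusing for $\nu=-1$. The unknown $q(\bt,x)$ is complex-valued, depends on $\bt=(t_0,\dots,t_N)\in\R^{N+1}$, and decays in $x\in\R$. The differential polynomials $F_n(q)=(i\partial_x)^nq+\dots$ are defined in Section \ref{sec:lax}. The sequence begins with $F_0=q$, $F_1=iq_x$ and
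\begin{align*}
 F_2&=-q_{xx}+2\nu|q|^2q, \tag{NLS}\\
 F_3&=-i(q_{xxx}-6\nu|q|^2q_x), \tag{complex mKdV}\\
 F_4&=q_{xxxx}-\nu\big(8|q|^2q_{xx}+2q^2\bar q_{xx}+4|q_x|^2q+6q_x^2\bar q\big)+6|q|^4q.
\end{align*}
All of these equations are invariant under the scaling
\begin{equation}\label{scaling}
 q_\mu(\bt,x)=\mu\, q\big((\mu^nt_n)_{0\le n\le N},\mu x\big),\qquad \mu>0,
\end{equation}
so they share the critical Sobolev exponent $-\frac12$. Well-posedness in the whole subcritical range is known for $n=2,3$ \cite{HKV}. The results available for general $n$ require a number of derivatives that grows with $n$. Theorem \ref{thm:main} below removes this requirement. Theorem \ref{thm:sG} applies the same argument to a singular limit, which we describe first.

\subsection{From sine-Gordon to NLS}

Let $f=\sinh$ if $\nu=1$ and $f=\sin$ if $\nu=-1$. The equation
\begin{equation}\tag{$\sG$}\label{sG}
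 u_{tt}-u_{xx}+f(u)=0
\end{equation}
for real $u$ is globally well-posed for $(u,u_t)\in H^1\times L^2$. It preserves the Schwartz class and the energy
\[
 \cH(u)=\int_\R \tfrac12u_t^2+\tfrac12u_x^2+\nu(f'(u)-1)\,dx .
\]
For small $\eps>0$ we introduce $X=\eps x$, $T=\eps^2t/2$, and
\begin{equation}\label{vq}
 v_\eps(T,X)=\frac{e^{it}}{4\eps}(u+iu_t)(t,x),\qquad
 q_\eps(T,X)=\frac{e^{it}}{4\eps}\big(f(u)+i(u_t+u_x)\big)(t,x).
\end{equation}
The speed of light in the variables $(T,X)$ is $2/\eps$, so $\eps\to0$ is the nonrelativistic limit. Formally, $v_\eps$ tends to a solution of $(\NLS_2)$. The function $q_\eps$ is a modification of $v_\eps$ adapted to the Lax operator.

\subsection{Approximation of transmission coefficients and Jost matrices}

The scattering problems in this paper all have the form
\begin{equation}\label{ZS}
 \psi_x=A\psi,\qquad A=-iz\sigma_3+\begin{pmatrix}d&q\\ r&-d\end{pmatrix},\qquad \sigma_3=\diag(1,-1).
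\end{equation}
If $q,r,d$ are Schwartz and $\Imag z>0$, there are unique solutions with $e^{izx}\psi^-\to(1,0)^T$ as $x\to-\infty$ and $e^{-izx}\psi^+\to(0,1)^T$ as $x\to\infty$. We call
\[
 \Psi(x,z)=\big(e^{izx}\psi^-\,\big|\,e^{-izx}\psi^+\big)\qquad\text{and}\qquad a(z)=\det\Psi(x,z)
\]
the Jost matrix and the transmission coefficient. The diagonal entries of $\Psi(x,z)$ are the transmission coefficients of the restrictions of the potential to $(-\infty,x)$ and $(x,\infty)$. The NLS hierarchy corresponds to $d=0$ and $r=\nu\bar q$, and then we write $\Psi(x,z;q)$ and $a(z;q)$.

Our starting point is the work \cite{We} of R.~Wegner, which relates the NLS hierarchy with nonzero boundary conditions to the KdV hierarchy. Instead of comparing the flows one by one, Wegner shows that the transmission coefficient of a Dirac operator in the nonrelativistic regime is approximated by those of two Schr\"odinger operators \cite[Proposition 1.3]{We}. This single statement matches all the conserved quantities and leads to bounds that are uniform in the small parameter. The following is its counterpart for \eqref{sG}. The rescaled transmission coefficient $a^{\sG}_\eps$ is defined in Section \ref{sec:lax} and does not depend on time.

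\begin{proposition}\label{prop:approx}
Let $-\frac12<s<0$. There are $\delta,C>0$ with the following property. If $0<\eps\le\frac14$ and $u$ is a Schwartz solution of \eqref{sG} with $\cH(u)\le\delta$ and $\|q_\eps(T)\|_{H^s}\le\delta$, then
\[
 \big|\log a^{\sG}_\eps(i\kappa;u)-\log a(i\kappa;q_\eps(T))\big|\le C\,\cH(u)\qquad\text{for } 1\le\kappa\le\frac1{4\eps}.
\]
\end{proposition}

In \cite{We} the solutions are then compared by Gr\"onwall's lemma, at a cost of derivatives that grows with the order of the flow. Our main observation is that this step can be dispensed with if the spectral approximation is carried out for the whole Jost matrix. The Jost matrices of a smooth solution at two times are related by an entire matrix function $M(z)$. The differential equation defining $M$ involves many derivatives of the solution. Nevertheless, $M$ can be bounded in terms of the $H^s$ norms at the two times alone. It therefore survives in rough or singular limits (Proposition \ref{prop:closed}), where it determines the solution uniquely (Proposition \ref{prop:unique}).

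Several ingredients have a history. Multiscale limits were studied formally at the level of Lax pairs by V.~E.~Zakharov and E.~A.~Kuznetsov \cite{ZK}. Convergence of Jost solutions in the KdV limit of the intermediate long wave equation is proved in \cite{KVW}. Our uniqueness proof is a version of the Liouville argument for Riemann--Hilbert problems \cite{BC,FT}, with the Phragm\'en--Lindel\"of principle used as in C.~Bennewitz's proof of the Borg--Marchenko theorem \cite{Be}. A construction of the KdV flow from Weyl functions is due to S.~Kotani \cite{Ko}. The bound on $M$ near the real axis uses a simple case of the Levinson--Sj\"oberg theorem, see \cite{Do}.

\subsection{Review of well-posedness and approximation results}

By a \emph{Schwartz solution} of the hierarchy we mean a function $q\in C^\infty(\R^{N+1};\mathcal S(\R))$ that solves \eqref{NLSn} for $n=0,\dots,N$. We use the classical fact that every Schwartz function is the initial value of a Schwartz solution. It comes from inverse scattering: see R.~Beals and R.~Coifman \cite{BC} for generic data and X.~Zhou \cite{Zh1,Zh2} for general data. Our proofs need it only for a dense set of Schwartz data containing those that are small in $L^1$.

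A priori bounds in $H^s$ down to $s>-\frac12$ were derived from the transmission coefficient by H.~Koch and D.~Tataru \cite{KT} and by R.~Killip, M.~Vi\c san and X.~Zhang \cite{KVZ}. These bounds apply to all flows, but do not control differences of solutions. B.~Harrop-Griffiths, R.~Killip and M.~Vi\c san \cite{HKV} proved global well-posedness for $n=2,3$ and all $s>-\frac12$. They combined the commuting flows of \cite{KV} with local smoothing estimates for each of the two equations.

For higher flows, A.~Gr\"unrock \cite{Gr} (odd $n$, real $q$) and J.~Adams \cite{Ad} (even $n$) proved well-posedness by contraction arguments. In the $H^s$ scale their threshold is $(n-2)/4$, below which they show that uniform continuity of the flow fails in general. For the KdV hierarchy, well-posedness in $H^{-1}$ is due to \cite{KV,BKV} for the first two nonlinear flows, and to F.~Klaus, H.~Koch and B.~Liu \cite{KKL} in general. The last work also covers the real Gardner hierarchy in $L^2$. We know of no previous well-posedness result for \eqref{NLSn} in $H^s$ with $n\ge4$ and $s<0$.

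The NLS limit of nonlinear Klein--Gordon equations has been justified for smooth envelopes in \cite{KSM} and for finite-energy solutions in \cite{MNO,MN}. In the results known to us, the limiting data lie at least in $L^2$. Other integrable limits have recently been treated for rough data. The NLS limit of the Ablowitz--Ladik system holds in $L^2$ \cite{KOVW}, and the KdV limit of the Fermi--Pasta--Ulam system holds locally in time for $s>-\frac34$ \cite{KL}. Uniqueness criteria suited to identifying rough KdV and mKdV limits are given in \cite{Ou}.

\subsection{Well-posedness of the hierarchy and approximation of sine-Gordon}

\begin{theorem}[Sharp well-posedness of the NLS hierarchy]\label{thm:main}
Let $N\ge2$ and $\nu\in\{1,-1\}$.
\begin{enumerate}
\item[(i)] Let $s>-\frac12$. There is a unique continuous map $\Phi:\R^{N+1}\times H^s\to H^s$ such that $\Phi(\bt,q(\bo))=q(\bt)$ for every Schwartz solution $q$. It satisfies
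\[
 \Phi(\bt+\bt',\cdot)=\Phi(\bt,\Phi(\bt',\cdot)),\qquad \sup_{\bt}\|\Phi(\bt,p)\|_{H^s}\le C(s,R)\quad\text{if }\|p\|_{H^s}\le R.
\]
Moreover, if $\bt_j\to\bt$ and $p_j\wto p$ weakly in $H^s$, then $\Phi(\bt_j,p_j)\wto\Phi(\bt,p)$.
\item[(ii)] Let $s\le-\frac12$ and $n\ge2$. There are Schwartz solutions $q_j$ of \eqref{NLSn} and times $\tau_j\to0$ such that $\|q_j(0)\|_{H^s}\to0$ and $\inf_j\|q_j(\tau_j)\|_{H^s}>0$.
\end{enumerate}
\end{theorem}

As in \cite{KV,HKV}, well-posedness means that the solution map extends continuously. For $s\ge N$ each $F_n$ is continuous from $H^s$ to $L^2$, so the equations then hold in the ordinary sense.

\begin{theorem}[Nonrelativistic limit of sine- and sinh-Gordon]\label{thm:sG}
Let $-\frac12<s<0$ and $p\in H^s$. Let $(u_\eps,\partial_tu_\eps)\in C(\R;H^1\times L^2)$ solve \eqref{sG}, and define $v_\eps$ from $u_\eps$ by \eqref{vq}. Suppose that, as $\eps\to0$,
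\begin{equation}\label{hyp}
 v_\eps(0)\to p\ \text{ in }H^s,\qquad \cH(u_\eps)=o(\eps^{1+2s}).
\end{equation}
Then $\limsup_{\eps\to0}\sup_{T\in\R}\|v_\eps(T)\|_{H^s}<\infty$. If $q$ is the solution of $(\NLS_2)$ with $q(0)=p$, then for every $T_*>0$
\[
 \lim_{\eps\to0}\ \sup_{|T|\le T_*}\|v_\eps(T)-q(T)\|_{H^s}=0 .
\]
\end{theorem}

\subsection{Examples}

\begin{example}[Individual flows]
For $n=2,3$, Theorem \ref{thm:main} gives a new proof of the well-posedness theorem of \cite{HKV}. For the fourth-order equation $iq_t=F_4(q)$ it lowers the threshold of \cite{Ad} from $s\ge\frac12$ to $s>-\frac12$. Restricting $\Phi$ to a line through $\bo$ covers every equation $iq_t=\sum_nc_nF_n(q)$ with real $c_n$. Restricting to real data and odd $n$ covers the mKdV hierarchy.
\end{example}

\begin{example}[Admissible data for sine-Gordon]
Every $p\in H^s$ occurs in Theorem \ref{thm:sG}. Let $v_\eps(0)$ be the projection of $p$ onto the frequencies $|\xi|\le1/\eps$, and define the data of $u_\eps$ by \eqref{vq}. Then $\cH(u_\eps)\lesssim\eps\|v_\eps(0)\|_{L^2}^2=o(\eps^{1+2s})$ by dominated convergence. If $p\notin L^2$, the mass of $v_\eps(0)$ tends to infinity.
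\end{example}

\subsection{Notations and definitions}

We write $\langle z\rangle=(1+|z|^2)^{1/2}$, and $|M|$ for the operator norm of a matrix. The bilinear extension of $\int gh\,dx$ is $\langle g,h\rangle$, and the Fourier transform is unitary. We set
\[
 J=\begin{pmatrix}0&1\\ \nu&0\end{pmatrix}
\]
and call a matrix function \emph{$J$-real} if $M(\bar z)=J\overline{M(z)}J^{-1}$, with entrywise conjugation. This property passes to products and inverses, and it implies $|M(\bar z)|=|M(z)|$.

For $-\frac12<s<0$ and $\kappa>0$ we put $g^\kappa(x)=\kappa^{-1}g(x/\kappa)$ and $\|g\|_\kappa=\|g^\kappa\|_{H^s}$. By Plancherel's theorem,
\begin{equation}\label{kappa}
 \|g\|_\kappa^2\le\min\big\{\kappa^{-1-2s}\|g\|_{H^s}^2,\ \kappa^{-1}\|g\|_{L^2}^2\big\}\qquad\text{for }\kappa\ge1 .
\end{equation}
For such $s$ we also use the space $Y$ with norm $\|g\|_Y=\|g\|_{L^\infty}+\|g'\|_{H^s}$. It contains $H^{1+s}$.

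\section{Definition and approximation of the Jost matrices}

\subsection{Lax pairs}\label{sec:lax}

Take $d=0$ and $r=\nu\bar q$ in \eqref{ZS}. We recall the construction of the hierarchy \cite{AKNS,FT}. There is a unique formal series $G=\sigma_3+\sum_{k\ge1}(2z)^{-k}G_k$ with $G_x=[A,G]$ and $G^2=I$. The matrices $G_k$, $k\ge1$, are traceless, and their entries are differential polynomials in $q,\bar q$ without constant term. With $G_0=\sigma_3$, set
\[
 F_n=-\frac i2(G_{n+1})_{12},\qquad B_n=-\frac i2\sum_{k=0}^n(2z)^{n-k}G_k .
\]
Then $B_n$ is $J$-real, and \eqref{NLSn} is equivalent to $\partial_{t_n}A-\partial_xB_n+[A,B_n]=0$.

\begin{lemma}\label{lem:M}
Let $q$ be a Schwartz solution, let $\bt\in\R^{N+1}$, and put $\theta_\bt(z)=\frac12\sum_nt_n(2z)^n$. For each $x$ there is an entire $J$-real function $M(x,\cdot):\C\to SL_2(\C)$ such that
\begin{equation}\label{link0}
 M(x,z)\Psi(x,z;q(\bo))=\Psi(x,z;q(\bt))e^{-i\theta_\bt(z)\sigma_3},\qquad\Imag z>0.
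\end{equation}
In particular, $a(z;q(\bt))=a(z;q(\bo))$.
\end{lemma}

\begin{proof}
Evaluate $B=\sum_nt_nB_n$ and $\psi^\mp$ at time $\tau\bt$, $0\le\tau\le1$. By the zero-curvature equation, $(\partial_\tau-B)\psi^\mp$ solves \eqref{ZS}. Since $B\to-i\theta_\bt\sigma_3$ as $|x|\to\infty$, the asymptotics at $\mp\infty$ identify this solution as $\pm i\theta_\bt\psi^\mp$. Thus $e^{\mp i\theta_\bt\tau}\psi^\mp$ solves $\partial_\tau\psi=B\psi$. Let $M$ be the propagator of this equation from $\tau=0$ to $\tau=1$. It has the stated properties because $B$ is a traceless $J$-real polynomial in $z$.
\end{proof}

For \eqref{sG} we use the Lax pair in laboratory coordinates \cite{Ka}. With $K=i\sigma_3J$, it reads
\begin{align*}
 A^{\sG}&=\tfrac14\big(-(\lambda-\lambda^{-1}f'(u))\,i\sigma_3+(u_t+u_x)K+\lambda^{-1}f(u)J\big),\\
 B^{\sG}&=\tfrac14\big(-(\lambda+\lambda^{-1}f'(u))\,i\sigma_3+(u_t+u_x)K-\lambda^{-1}f(u)J\big).
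\end{align*}
The relations $[i\sigma_3,J]=2K$, $[i\sigma_3,K]=-2J$, $[J,K]=-2\nu i\sigma_3$ and $f''=\nu f$ give
\[
 \partial_tA^{\sG}-\partial_xB^{\sG}+[A^{\sG},B^{\sG}]=\tfrac14(u_{tt}-u_{xx}+f(u))K .
\]
The nonrelativistic regime is $\lambda\approx1$. For $|z|\le1/(4\eps)$ we set $\lambda=2\eps z+\sqrt{1+4\eps^2z^2}$, so that $\lambda-\lambda^{-1}=4\eps z$ and $|\lambda^{-1}-1|\lesssim\eps|z|$. As a function of $X$, the matrix $\eps^{-1}e^{it\sigma_3/2}A^{\sG}e^{-it\sigma_3/2}$ has the form \eqref{ZS} with
\begin{equation}\label{entries}
 q=q_\eps+(\lambda^{-1}-1)g_\eps,\qquad r=\nu\big(\bar q_\eps+(\lambda^{-1}-1)\bar g_\eps\big),\qquad d=\frac{i(f'(u)-1)}{4\eps\lambda},
\end{equation}
where $g_\eps=e^{it}\Real(e^{-it}q_\eps)$. Note that
\begin{equation}\label{dsmall}
 \|g_\eps\|_\kappa\le\|q_\eps\|_\kappa,\qquad \|d\|_{L^1(dX)}\lesssim\cH(u).
\end{equation}
Let $\Psi_\eps(T;X,z)$ be the Jost matrix of this problem, and let $a_\eps^{\sG}=\det\Psi_\eps$. For a Schwartz solution, $B^{\sG}\to-\frac i2\sqrt{1+4\eps^2z^2}\,\sigma_3$ as $|x|\to\infty$. The proof of Lemma \ref{lem:M} therefore gives
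\begin{equation}\label{linksG}
 M_\eps\Psi_\eps(0)=\Psi_\eps(T)e^{-i\theta_\eps\sigma_3},\qquad \theta_\eps(z)=T\eps^{-2}\big(\sqrt{1+4\eps^2z^2}-1\big).
\end{equation}
Here $M_\eps$ is $e^{it\sigma_3/2}$ times the propagator of $\partial_t\psi=B^{\sG}\psi$. It is holomorphic and $J$-real on $|z|<1/(4\eps)$, with determinant one. In particular, $a^{\sG}_\eps$ is conserved.

\subsection{Jost solutions for rough potentials}

In this subsection and the next we fix $-\frac12<s<0$. We use three estimates:
\begin{align}
 \|\mathbf 1_Ig\|_{H^{\pm s}}&\lesssim\|g\|_{H^{\pm s}}&&\text{uniformly over intervals }I,\label{P1}\\
 \|gh\|_{H^s}&\lesssim\|g\|_Y\|h\|_{H^s},\label{P2}\\
 \textstyle\sum_k\|\mathbf 1_{I_k}g\|_{H^s}^2&\lesssim\|g\|_{H^s}^2&&\text{for disjoint intervals }I_k.\label{P3}
\end{align}
The first is classical \cite{St}. For the second, split $g$ into a low-frequency part in $W^{1,\infty}$ and a high-frequency part in $H^{1+s}$. Both are multipliers on $H^s$, since $1+s>\frac12>|s|$. It follows that $Y$ is a Banach algebra, up to equivalence of norms. For the third, note that functions $h_k$ vanishing outside $I_k$ satisfy
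\[
 \Big|\sum_k(h_k(x)-h_k(x'))\Big|^2\le2\sum_k|h_k(x)-h_k(x')|^2 .
\]
The Gagliardo form of the $H^{-s}$ norm then gives $\|\sum h_k\|_{H^{-s}}^2\lesssim\sum\|h_k\|_{H^{-s}}^2$. Duality and \eqref{P1} yield \eqref{P3}.

The diagonal potential $d$ can be removed. With $h(x)=\int_{-\infty}^xd$ we have
\begin{equation}\label{gauge}
 \Psi(x,z;q,r,d)=e^{h(x)\sigma_3}\,\Psi(x,z;e^{-2h}q,e^{2h}r,0)\,\diag(1,e^{h(\infty)}).
\end{equation}
Write $e^{\pm2h}-1=\int(e^{\pm2h})'(x')\mathbf 1_{(x',\infty)}\,dx'$ and apply \eqref{P1} after rescaling. This gives, uniformly in $\kappa>0$,
\begin{equation}\label{gauge2}
 \|(e^{\pm2h}-1)g\|_\kappa\lesssim\|d\|_{L^1}\|g\|_\kappa\qquad\text{if }\|d\|_{L^1}\le1 .
\end{equation}

Now let $d=0$. We discuss only the first column $m=(m_1,m_2)^T$ of $\Psi$. The second is reduced to it by reflecting $x$ and exchanging the two components. The equations for $m$ are
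\begin{equation}\label{ode}
 m_1'=qm_2,\qquad m_2'=2izm_2+rm_1 .
\end{equation}
Put $R_z=(\partial_x-2iz)^{-1}$ and $(I_qg)(x)=\langle q,\mathbf 1_{(-\infty,x)}g\rangle$. The Jost solution satisfies
\begin{equation}\label{int}
 m_1=1+I_qm_2,\qquad m_2=R_z(rm_1).
\end{equation}
These equations make sense for $q,r\in H^s$. Indeed, \eqref{P1}, \eqref{P2} and the symbol of $R_z$ give
\begin{equation}\label{maps}
 \|I_qg\|_Y\lesssim\|q\|_{H^s}\|g\|_{H^{1+s}},\qquad
 \|R_z(rg)\|_{H^{1+s}}\lesssim\frac{\langle z\rangle}{\Imag z}\|r\|_{H^s}\|g\|_Y .
\end{equation}

\begin{lemma}\label{lem:small}
There is $\eta_0>0$ such that the following holds whenever $q,r\in H^s$, $\Imag z>0$, and
\[
 \eta:=\frac{|z|}{\Imag z}\big(\|q\|_{|z|}+\|r\|_{|z|}\big)<\eta_0 .
\]
\begin{enumerate}
\item[(i)] The system \eqref{int} has a unique solution $m\in Y\times H^{1+s}$. Every solution of \eqref{ode} in this space is a constant multiple of $m$.
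\item[(ii)] The resulting Jost matrix satisfies $\sup_x|\Psi(x,z)-I|\le C\eta\le\frac14$. If $|z|=1$, then $\|m_1-1\|_Y+\|m_2\|_{H^{1+s}}\lesssim\eta$.
\item[(iii)] The function $a=1+\langle q,m_2\rangle$ is holomorphic in $(q,r)$ and agrees with the transmission coefficient for Schwartz potentials. Moreover,
\[
 \log a=\langle q,R_zr\rangle+O(\eta^4),\qquad \langle q,R_zr\rangle=O(\eta^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $(x,z,q,r)\mapsto(\kappa x,z/\kappa,q^\kappa,r^\kappa)$ with $\kappa=|z|$ reduces the lemma to $|z|=1$. By \eqref{maps}, the operator $Sg=I_qR_z(rg)$ then has norm $O(\eta^2)$ on $Y$. Hence $m_1=\sum_{k\ge0}S^k1$, and the estimates and holomorphy follow. For Schwartz potentials, letting $x\to\infty$ gives $\det\Psi=m_1(\infty)=1+\langle q,m_2\rangle$.

If $\tilde m\in Y\times H^{1+s}$ solves \eqref{ode}, then $\tilde m_2=R_z(r\tilde m_1)$, and $\tilde m_1-S\tilde m_1$ has derivative zero. It equals a constant $c$, so $\tilde m=cm$.
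\end{proof}

By \eqref{kappa}, $\eta\to0$ as $z\to\infty$ in any closed subsector of the upper half-plane, uniformly for $q,r$ in bounded subsets of $H^s$. Near the real axis a crude bound will suffice.

\begin{lemma}\label{lem:large}
Let $q,r$ be Schwartz with $\|q\|_{H^s}+\|r\|_{H^s}\le R$, and let $d=0$. Then
\[
 \sup_x|\Psi(x,z)|\le\exp\big(C(s,R)\,\langle z\rangle^6(\Imag z)^{-3}\big)\qquad\text{for }\Imag z>0 .
\]
\end{lemma}

\begin{proof}
Set $\Lambda=\langle z\rangle^2/\Imag z\ge1$ and let $c>0$ be small. Going from left to right, divide $\R$ into intervals $I$ with
\[
 \|\mathbf 1_Iq\|_{H^s}^2+\|\mathbf 1_Ir\|_{H^s}^2\le c^2\Lambda^{-2},
\]
with equality except on the last interval. By \eqref{P3} their number is $O(1+R^2\Lambda^2)$.

On $I=(b,b')$, the function $m$ agrees with the solution of
\[
 \tilde m_1=m_1(b)+I_{\mathbf 1_Iq}\tilde m_2,\qquad \tilde m_2=m_2(b)e^{2iz|x-b|}+R_z(\mathbf 1_Ir\,\tilde m_1).
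\]
Here $m(b)=(1,0)^T$ if $b=-\infty$. The agreement holds because $R_zg(x)=\int_{-\infty}^xe^{2iz(x-x')}g(x')\,dx'$, so that $\tilde m$ solves the same initial value problem as $m$ on $I$. Since $\|e^{2iz|x-b|}\|_{H^1}\lesssim\Lambda$, the estimates \eqref{maps} give
\[
 \|\tilde m_1\|_Y\le|m_1(b)|+Cc\|\tilde m_2\|_{H^{1+s}},\qquad
 \|\tilde m_2\|_{H^{1+s}}\le C\Lambda|m_2(b)|+Cc\|\tilde m_1\|_Y .
\]
For small $c$ the system is a contraction, and $\sup_I|m|\le C\Lambda|m(b)|$. Iterating over the intervals gives $\log\sup|m|\le C(s,R)\Lambda^3$.
\end{proof}

\subsection{Linked potentials and their weak limits}

The next definition retains the part of \eqref{link0} that is stable under weak convergence. The diagonal factor $D$ allows for portions of the potentials that escape to spatial infinity.

\begin{definition}\label{def:link}
Let $\theta$ be a polynomial and $p^0,p^1\in H^s$. We say that $p^1$ is \emph{$\theta$-linked} to $p^0$ if for every $x\in\R$ there is an entire $J$-real function $M(x,\cdot):\C\to SL_2(\C)$ of finite order with the following property. On each ray $\arg z=\alpha\in(0,\pi)$, beyond a radius independent of $x$,
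\begin{equation}\label{link}
 M(x,z)\Psi(x,z;p^0)=\Psi(x,z;p^1)e^{-i\theta(z)\sigma_3}D(x,z),
\end{equation}
where $D(x,z)$ is diagonal and tends to $I$ as $z\to\infty$ on the ray.
\end{definition}

\begin{proposition}\label{prop:unique}
Given $\theta$ and $p^0\in H^s$, at most one $p^1\in H^s$ is $\theta$-linked to $p^0$.
\end{proposition}

\begin{proof}
Suppose that both $(p^1,M,D)$ and $(\tilde p^1,\tilde M,\tilde D)$ satisfy Definition \ref{def:link}. Fix $x$. The function $E=M\tilde M^{-1}$ is entire, $J$-real and of finite order. Since diagonal matrices commute, the exponentials in \eqref{link} cancel and
\begin{equation}\label{E}
 E(z)=\Psi(x,z;p^1)\,D\tilde D^{-1}\,\Psi(x,z;\tilde p^1)^{-1}.
\end{equation}
By Lemma \ref{lem:small}, $E\to I$ on every ray in the open upper half-plane. The same holds in the lower half-plane because $E$ is $J$-real. Choose an integer $\ell$ larger than the order of $E$. The nonreal rays $\arg z=\pi(k+\frac12)/\ell$ divide $\C$ into sectors of opening $\pi/\ell$. By the Phragm\'en--Lindel\"of principle, $E$ is bounded on each sector. Liouville's theorem gives $E\equiv I$.

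Now fix $z=i\kappa$ with $\kappa$ large. By \eqref{E}, the first columns of the two Jost matrices are proportional at every $x$. So both potentials have the same quotient $w=m_2/m_1$. After rescaling to $\kappa=1$ we have $\|w\|_Y\lesssim\eta$, and \eqref{ode} implies $w'=2izw+r-qw^2$. Subtracting the two Riccati equations gives
\[
 \nu\,\overline{(p^1-\tilde p^1)}=(p^1-\tilde p^1)w^2 .
\]
Hence $\|p^1-\tilde p^1\|_\kappa\le C\eta^2\|p^1-\tilde p^1\|_\kappa$ by \eqref{P2}. For large $\kappa$ this forces $p^1=\tilde p^1$.
\end{proof}

\begin{proposition}\label{prop:closed}
Let $\rho_j\to\infty$ and $p^0,p^1\in H^s$. For $k\in\{0,1\}$ let $\Psi_j^k$ be the Jost matrix of \eqref{ZS} with Schwartz entries $q_j^k,r_j^k,d_j^k$. These may depend on $z$, holomorphically for $|z|<\rho_j$ as elements of $L^1$. Assume the following.
\begin{enumerate}
\item[(a)] The functions $q_j^k,r_j^k$ are bounded in $H^s$ uniformly in $j$ and $z$, and $\sup_z\|d_j^k\|_{L^1}\to0$.
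\item[(b)] For each $z$, $q_j^k\wto p^k$ and $r_j^k\wto\nu\overline{p^k}$ in $H^s$.
\item[(c)] The functions $\theta_j$ converge locally uniformly to a polynomial $\theta$. For each $x$ there is a holomorphic $J$-real function $M_j(x,\cdot):\{|z|<\rho_j\}\to SL_2(\C)$ with
\[
 M_j\Psi_j^0=\Psi_j^1e^{-i\theta_j\sigma_3}\qquad\text{for }\Imag z>0 .
\]
\end{enumerate}
Then $p^1$ is $\theta$-linked to $p^0$.
\end{proposition}

\begin{proof}
By \eqref{gauge} and \eqref{gauge2}, removing $d_j^k$ changes the potentials by $o(1)$ in $H^s$ and the Jost matrices by factors $I+o(1)$, uniformly in $x$ and $z$. So Lemmas \ref{lem:small} and \ref{lem:large} apply up to these factors. Fix $x$ and put $a_j=\det\Psi_j^0$. This function is holomorphic on the upper half of the disc $|z|<\rho_j$.

\smallskip
\noindent\textbf{Compactness of $M_j$.} Fix a large $\rho$. Take $j$ so large that $\rho_j>6\rho$ and $|\theta_j-\theta|\le1$ on $|z|\le6\rho$. Given $z=\xi+iy$ with $|z|\le2\rho$ and $y>0$, set $z_0=\xi+2i\rho$ and consider the discs
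\[
 \Delta=\{|\zeta-z|<y/2\}\ \subset\ \Delta_0=\{|\zeta-z_0|<2\rho-y/2\}.
\]
On $\Delta_0$ we have $|\zeta|\le6\rho$ and $\Imag\zeta\ge y/2$. By (c), $a_jM_j=\Psi_j^1e^{-i\theta_j\sigma_3}\operatorname{adj}\Psi_j^0$. Lemma \ref{lem:large} therefore gives
\[
 \log^+|a_j|\lesssim\rho^6y^{-3},\qquad \log^+|a_jM_j|\lesssim\rho^6y^{-3}+\rho^{\ell}\qquad\text{on }\Delta_0,
\]
where $\ell=\max\{\deg\theta,0\}$. Since $\rho$ is large and $|z_0|\le\sqrt2\Imag z_0$, Lemma \ref{lem:small} gives $|a_j(z_0)|\ge\frac12$. The sub-mean value inequality for $\log|a_j|$ at $z_0$ now controls the effect of any zeros of $a_j$:
\[
 \int_{\Delta_0}\log^-|a_j|\le\int_{\Delta_0}\big(\log^+|a_j|+\log2\big)\lesssim\rho^8y^{-3}.
\]
As $\log^+|M_j|$ is subharmonic, we conclude that
\[
 \log^+|M_j(z)|\le\frac1{|\Delta|}\int_\Delta\big(\log^+|a_jM_j|+\log^-|a_j|\big)\lesssim\rho^{8+\ell}\,|\Imag z|^{-5}.
\]
The same bound holds for $\Imag z<0$ because $M_j$ is $J$-real. Lemma \ref{lem:sub} removes the singular factor:
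\[
 \limsup_{j\to\infty}\ \sup_{|z|\le\rho}\log^+|M_j(z)|\le C\rho^{8+\ell},
\]
with $C$ independent of $\rho$. By Montel's theorem, a subsequence of $M_j$ converges locally uniformly to an entire function $M$ of finite order. It is $J$-real and has determinant one.

\smallskip
\noindent\textbf{Limits of the Jost matrices.} Fix a ray, and a point $z$ on it so far out that Lemma \ref{lem:small} applies to all the potentials involved. The radius required does not depend on $x$. After removing $d_j^k$, the first column of $\Psi_j^k(\cdot,z)$ is bounded in $Y\times H^{1+s}$. Along a further subsequence it converges in $H^\sigma_{\rm loc}$ for all $\sigma<1+s$, to a limit in $Y\times H^{1+s}$. In particular it converges locally uniformly and in $H^{-s}_{\rm loc}$.

Together with (b), this allows us to pass to the limit in \eqref{ode}. By Lemma \ref{lem:small}(i), the limit is a multiple of the first column of $\Psi(\cdot,z;p^k)$. The second column is treated in the same way. Thus
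\[
 \Psi_j^k(x,z)\to\Psi(x,z;p^k)D^k
\]
with $D^k$ diagonal. Lemma \ref{lem:small}(ii) and \eqref{kappa} give $|D^k-I|\lesssim|z|^{-1/2-s}$ on the ray. Passing to the limit in (c) gives \eqref{link} with $D=D^1(D^0)^{-1}$.
\end{proof}

\subsection{Conserved energies}

We use the energies of \cite{KT,KVZ}. What matters here is that they are uniformly convex near the origin.

\begin{lemma}\label{lem:energy}
For every $s>-\frac12$ there are $\delta,c\in(0,1)$ and a $C^2$ functional $E_s$ on $\{\|q\|_{H^s}<\delta\}$ whose value at a Schwartz function $q$ is determined by $a(\cdot\,;q)$. On this ball,
\begin{gather}
 c\|q\|_{H^s}^2\le E_s(q)\le c^{-1}\|q\|_{H^s}^2,\label{coercive}\\
 E_s(p)\ge E_s(q)+E_s'(q)(p-q)+c\|p-q\|_{H^s}^2.\label{convex}
\end{gather}
\end{lemma}

\begin{proof}
It suffices to find a $C^2$ functional determined by $a$ that equals a coercive quadratic form up to $O(\|q\|_{H^s}^4)$. Its Hessian is then uniformly positive on a small ball. For $-\frac12<s<0$ we take
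\begin{equation}\label{Es}
 E_s(q)=\nu\int_1^\infty\kappa^{2s}\log|a(i\kappa;q)|\,d\kappa .
\end{equation}
By Lemma \ref{lem:small}(iii), its quadratic part is $\int\omega(\xi)|\hat q(\xi)|^2d\xi$, where
\[
 \omega(\xi)=\int_1^\infty\frac{2\kappa^{1+2s}}{4\kappa^2+\xi^2}\,d\kappa\approx\langle\xi\rangle^{2s}.
\]
The remainder is the real part of a holomorphic function of $(q,r)$, evaluated at $r=\nu\bar q$. By \eqref{kappa}, this function is bounded by
\[
 C(\|q\|_{H^s}+\|r\|_{H^s})^4\int_1^\infty\kappa^{-2-2s}\,d\kappa ,
\]
and the integral is finite.

For $s\ge0$ we quote \cite[Theorem 1.1]{KT}. For either sign $\nu$, it provides a functional $E_s$, defined in terms of the transmission coefficient, which is real analytic near $0\in H^s$ and satisfies $|E_s(q)-\|q\|_{H^s}^2|\lesssim\|q\|_{H^s}^4$ there.
\end{proof}

If $p_j\wto p$ within a smaller ball, then \eqref{convex} gives
\begin{equation}\label{RR}
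 E_s(p)\le\liminf_jE_s(p_j),\qquad\text{and}\qquad E_s(p_j)\to E_s(p)\ \Longrightarrow\ \|p_j-p\|_{H^s}\to0 .
\end{equation}

\section{Construction and approximation of solutions}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of part (i)]
We apply Propositions \ref{prop:unique} and \ref{prop:closed} with the exponent $\min\{s,-\frac14\}$, and Lemma \ref{lem:energy} with the exponent $s$.

\smallskip
\noindent\textbf{A priori bounds.} Let $q$ be a Schwartz solution with $\|q(\bo)\|_{H^s}<c\delta/2$. By Lemma \ref{lem:M}, $E_s(q(\bt))$ is constant as long as $\|q(\bt)\|_{H^s}<\delta$. A continuity argument and \eqref{coercive} give
\begin{equation}\label{apriori}
 \|q(\bt)\|_{H^s}\le c^{-1}\|q(\bo)\|_{H^s}\qquad\text{for all }\bt .
\end{equation}
For $\mu\le1$ we have $\|\mu p(\mu\,\cdot)\|_{H^s}\le\mu^{1/2+\min\{s,0\}}\|p\|_{H^s}$. The scaling \eqref{scaling} therefore makes any bounded set of data small. Consequently, Schwartz solutions with $\|q(\bo)\|_{H^s}\le R$ satisfy $\sup_\bt\|q(\bt)\|_{H^s}\le C(s,R)$.

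\smallskip
\noindent\textbf{The flow in the weak topology.} Let $p\in H^s$ and $\bt_j\to\bt$. Let $q_j$ be any Schwartz solutions with $q_j(\bo)\wto p$; such solutions exist by density. The sequence $q_j(\bt_j)$ is bounded. By Lemma \ref{lem:M} and Proposition \ref{prop:closed}, each of its weak limit points is $\theta_\bt$-linked to $p$. By Proposition \ref{prop:unique} there is only one such potential, and we call it $\Phi(\bt,p)$. Thus
\begin{equation}\label{weak}
 q_j(\bo)\wto p,\quad\bt_j\to\bt\qquad\Longrightarrow\qquad q_j(\bt_j)\wto\Phi(\bt,p).
\end{equation}
Constant sequences show that $\Phi$ reproduces every Schwartz solution. The a priori bounds and the scaling symmetry pass to $\Phi$. Applying \eqref{weak} to the solutions $q_j(\bt'+\cdot)$, whose data converge weakly to $\Phi(\bt',p)$, proves the group law.

Now let $p_j\wto p$ be arbitrary elements of $H^s$, and let $\bt_j\to\bt$. Fix a metric for the weak topology on a sufficiently large ball. By \eqref{weak} we can choose Schwartz solutions $q_j$ such that $\|q_j(\bo)-p_j\|_{H^s}\le1/j$ and $q_j(\bt_j)$ is within distance $1/j$ of $\Phi(\bt_j,p_j)$. A second application of \eqref{weak} gives $\Phi(\bt_j,p_j)\wto\Phi(\bt,p)$.

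\smallskip
\noindent\textbf{Strong continuity.} By scaling it suffices to consider $\|p\|_{H^s}<c^2\delta/2$. Approximate $p$ strongly by Schwartz data. Then \eqref{weak} and \eqref{RR} give $E_s(\Phi(\bt,p))\le E_s(p)$. By \eqref{apriori}, the same argument applies to the datum $\Phi(\bt,p)$ and the time $-\bt$. The group law then yields
\begin{equation}\label{cons}
 E_s(\Phi(\bt,p))=E_s(p).
\end{equation}
If $p_j\to p$ strongly and $\bt_j\to\bt$, we now have both $\Phi(\bt_j,p_j)\wto\Phi(\bt,p)$ and
\[
 E_s(\Phi(\bt_j,p_j))=E_s(p_j)\to E_s(p)=E_s(\Phi(\bt,p)).
\]
The convergence is strong by \eqref{RR}. Uniqueness of $\Phi$ follows from the density of Schwartz data.
\end{proof}

\begin{proof}[Proof of part (ii)]
We follow the strategy used for $n=2,3$ in \cite{HKV}: we rescale a solution whose integral vanishes initially but not at a later time.

At $z=0$ we have $B_n\to0$ as $|x|\to\infty$. The propagator of \eqref{ZS} from $-\infty$ to $\infty$ at $z=0$ is therefore conserved by \eqref{NLSn}. Its $(1,2)$ entry is a convergent power series on $L^1$,
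\[
 b(q)=\int q\,dx+\nu b_3(q)+O(\|q\|_{L^1}^5),\qquad b_3(q)=\int_{x_1>x_2>x_3}q(x_1)\overline{q(x_2)}q(x_3)\,dx .
\]
For Schwartz $g$ we have $b_3(g')=-\int\overline{g'}g^2\,dx$.

Choose $g$ such that $\hat g\in C_c^\infty(0,\infty)$ is nonnegative, and positive on $[1,2]$. Put $g_1=-i(i\partial_x)^ng$. Let $q$ solve \eqref{NLSn} with $q(0)=\beta g'$, where $\beta>0$ is small. Then $\partial_tq(0)=\beta g_1'+O(\beta^2)$ in $L^1$. Differentiating the constant $b(q(t))$ at $t=0$ gives
\[
 \frac d{dt}\Big|_{t=0}\int q\,dx=-\nu\beta^3\frac d{d\tau}\Big|_{\tau=0}b_3(g'+\tau g_1')+O(\beta^4).
\]
The derivative on the right is a nonzero constant times
\[
 \iint(\xi_1+\xi_2)\big((\xi_1+\xi_2)^n-\xi_1^n-\xi_2^n\big)\hat g(\xi_1+\xi_2)\hat g(\xi_1)\hat g(\xi_2)\,d\xi_1d\xi_2,
\]
which is positive for $n\ge2$. So for every small $\beta$ there is $\tau\in(0,1)$ with $\hat q(\tau,0)\neq0$.

Now apply \eqref{scaling} and let $\mu\to\infty$. The support of $\hat g$ and Fatou's lemma give
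\[
 \|q_\mu(0)\|_{H^s}^2\lesssim\beta^2\mu^{1+2s},\qquad
 \liminf_{\mu\to\infty}\|q_\mu(\mu^{-n}\tau)\|_{H^s}^2\ge|\hat q(\tau,0)|^2\int\langle\xi\rangle^{2s}d\xi .
\]
For $s<-\frac12$ this proves the claim with $\beta$ fixed. For $s=-\frac12$ the last integral is infinite, so we let $\beta\to0$ and choose $\mu$ large depending on $\beta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}

\begin{proof}
For every $x$ we have $\int_0^{|u(x)|}\sqrt{2\nu(f'(v)-1)}\,dv\le\cH(u)$. Small energy therefore implies that $\|u\|_{L^\infty}$ is small, and then
\begin{equation}\label{energy}
 \|u\|_{H^1}^2+\|u_t\|_{L^2}^2\lesssim\cH(u),\qquad \|q_\eps\|_{L^2(dX)}^2\lesssim\eps^{-1}\cH(u).
\end{equation}
Let $q,r,d$ be given by \eqref{entries} at $z=i\kappa$. Put $\tilde q=e^{-2h}q$ and $\tilde r=e^{2h}r$ as in \eqref{gauge}. Then $a_\eps^{\sG}=e^{h(\infty)}a(i\kappa;\tilde q,\tilde r)$. By \eqref{dsmall} and \eqref{gauge2},
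\[
 |h(\infty)|\lesssim\cH(u),\qquad
 \|\tilde q-q_\eps\|_\kappa+\|\tilde r-\nu\bar q_\eps\|_\kappa\lesssim(\cH(u)+\eps\kappa)\|q_\eps\|_\kappa .
\]
All these potentials have $\|\cdot\|_\kappa$ norm $O(\|q_\eps\|_\kappa)=O(\delta)$. By Lemma \ref{lem:small}(iii) and Cauchy's estimate, the derivative of $\log a(i\kappa;\cdot,\cdot)$ is $O(\|q_\eps\|_\kappa)$ on the segment from $(q_\eps,\nu\bar q_\eps)$ to $(\tilde q,\tilde r)$. With \eqref{kappa} and \eqref{energy} we obtain
\begin{align*}
 |\log a^{\sG}_\eps(i\kappa;u)-\log a(i\kappa;q_\eps)|&\lesssim\cH(u)+(\cH(u)+\eps\kappa)\|q_\eps\|_\kappa^2\\
 &\lesssim\cH(u)+\eps\|q_\eps\|_{L^2}^2\lesssim\cH(u).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{thm:sG}}

\begin{proof}
Replacing $\eps$ by $\eps/\mu$ in \eqref{vq} replaces $v_\eps(T,X)$ by $\mu v_\eps(\mu^2T,\mu X)$. We may therefore assume that $\|p\|_{H^s}$ is as small as we wish. Fix a sequence $\eps\to0$ and times $T_\eps\in\R$. We must show that $v_\eps(T_\eps)$ is bounded in $H^s$, and that it converges to $q(T)$ if $T_\eps\to T$. For fixed $\eps$, the flow of \eqref{sG} is continuous on $H^1\times L^2$ over bounded time intervals. So we may also assume that each $u_\eps$ is a Schwartz solution. Write
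\[
 \gamma_\eps=\eps^{-1-2s}\cH(u_\eps),
\]
which tends to zero by \eqref{hyp}.

\smallskip
\noindent\textbf{From $v_\eps$ to $q_\eps$.} We have $4e^{-it}(q_\eps-v_\eps)=i\partial_Xu_\eps+\eps^{-1}(f(u_\eps)-u_\eps)$. By interpolation and \eqref{energy},
\[
 \|\partial_Xu_\eps\|_{H^s(dX)}\le\|\partial_Xu_\eps\|_{L^2(dX)}^{1+s}\|u_\eps\|_{L^2(dX)}^{-s}\lesssim\gamma_\eps^{1/2}.
\]
Define $\ell\in(1,2)$ by $1/\ell=\frac12-s$. The embedding $L^\ell\subset H^s$ gives
\[
 \eps^{-1}\|f(u_\eps)-u_\eps\|_{H^s(dX)}\lesssim\eps^{1/\ell-1}\|u_\eps\|_{L^{3\ell}(dx)}^3\lesssim\gamma_\eps^{1/2}\cH(u_\eps).
\]
Hence $\sup_T\|q_\eps-v_\eps\|_{H^s}\to0$, and it suffices to study $q_\eps$.

\smallskip
\noindent\textbf{Almost conservation of $E_s$.} The quantity
\[
 \mathcal I_\eps=\nu\int_1^{1/(4\eps)}\kappa^{2s}\log|a_\eps^{\sG}(i\kappa;u_\eps)|\,d\kappa
\]
does not depend on time. Suppose that $\|q_\eps(T')\|_{H^s}$ is small. For $\kappa\le1/(4\eps)$ we compare with \eqref{Es} by Proposition \ref{prop:approx}. For larger $\kappa$ we use
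\[
 |\log a(i\kappa;q_\eps)|\lesssim\|q_\eps\|_\kappa^2\lesssim(\eps\kappa)^{-1}\cH(u_\eps).
\]
Together these give
\[
 |E_s(q_\eps(T'))-\mathcal I_\eps|\lesssim\cH(u_\eps)\Big(\int_1^{1/(4\eps)}\kappa^{2s}d\kappa+\frac1\eps\int_{1/(4\eps)}^\infty\kappa^{2s-1}d\kappa\Big)\lesssim\gamma_\eps .
\]
By \eqref{coercive} and a continuity argument, $\|q_\eps(T')\|_{H^s}\lesssim\|p\|_{H^s}+o(1)$ for all $T'\in\R$. This proves the uniform bound. It also shows that
\begin{equation}\label{almost}
 E_s(q_\eps(T_\eps))=E_s(q_\eps(0))+O(\gamma_\eps)\to E_s(p).
\end{equation}

\smallskip
\noindent\textbf{Identification of the limit.} Let $T_\eps\to T$, and let $p^1$ be a weak limit point of $q_\eps(T_\eps)$. We apply Proposition \ref{prop:closed} to the entries \eqref{entries} at the times $0$ and $T_\eps$, on the discs of radius $1/(4\eps)$. Assumption (a) follows from the uniform bound and \eqref{dsmall}. Assumption (b) holds because $\lambda\to1$ for each fixed $z$. Assumption (c) is \eqref{linksG}, where $\theta_\eps(z)\to2Tz^2$ locally uniformly.

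Thus $p^1$ is $2Tz^2$-linked to $p$. This polynomial is $\theta_\bt$ for $\bt=(0,0,T,0,\dots,0)$, so $p^1=q(T)$ by Proposition \ref{prop:unique} and the construction of $\Phi$. Hence $q_\eps(T_\eps)\wto q(T)$. By \eqref{almost} and \eqref{cons} the energies converge as well, and \eqref{RR} gives strong convergence in $H^s$.
\end{proof}

\appendix
\section{A bound for subharmonic functions}

For completeness we prove the case of the Levinson--Sj\"oberg theorem used in Proposition \ref{prop:closed}.

\begin{lemma}\label{lem:sub}
Let $\rho\ge1$. Let $w\ge0$ be continuous on $|z|\le2\rho$ and subharmonic in the interior, with $w(z)\le L|\Imag z|^{-5}$. Then $w\le CL$ on $|z|\le\rho$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $\varrho(z)=2\rho-|z|$ and $W=\max\varrho^5w<\infty$. Fix an interior point $z$ and write $\varrho=\varrho(z)$. On the disc with center $z$ and radius $\varrho/2$ we have $w\le32W\varrho^{-5}$. The strip $|\Imag\zeta|\le\varrho/200$ occupies less than $\frac1{64}$ of this disc. Outside the strip, $w\le200^5L\varrho^{-5}$. The sub-mean value inequality gives
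\[
 \varrho^5w(z)\le\tfrac12W+200^5L .
\]
Hence $W\le2\cdot200^5L$. The claim follows because $\varrho\ge1$ on $|z|\le\rho$.
\end{proof}

\end{document}
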